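\documentclass[11pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\ee}{\mathfrak e}
\newcommand{\dd}{\mathfrak d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\EE}{\mathcal E}
\newcommand{\Tl}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\def\jump#1{{[\hspace{-2pt}[#1]\hspace{-2pt}]}}
\def\norm#1{\left\Vert #1\right\Vert}

\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem*{prop-non}{Proposition}
\newtheorem*{theorem-non}{Theorem}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\title{Global stability of the flat interface for gravity Stokes flow\\ with arbitrary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

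\begin{document}
\maketitle

\begin{abstract}
We consider two incompressible viscous fluids driven by gravity in the Stokes regime, in two or three dimensions, with the denser fluid below. We prove that in the whole space the flat interface attracts every solution of finite potential energy. The initial interface is not required to be small, smooth, symmetric or a graph, and the two viscosities are arbitrary. If the initial energy has a finite first moment, the energy decays at an algebraic rate whose exponent does not depend on the data. In a horizontally periodic strip the same bound holds up to a remainder, which is a power of the ratio between the size of the disturbance and the period. Finally, we show that a rate of this uniform kind cannot have an exponent larger than $1/3$ in dimension two or $2/5$ in dimension three, even if one only considers smooth initial graphs.
\end{abstract}

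{\small\tableofcontents}

\section{Introduction}

When a light viscous fluid rests on a heavier one and inertia is negligible, a disturbance of the surface between them is expected to level out under its own weight. Slow flows of this kind appear in geophysics and in sedimentation, and they are the zero Reynolds number limit of viscous internal waves. In this paper we show that the leveling takes place whatever the size and the shape of the disturbance.

Let $d\in\{2,3\}$, write $x=(x',y)$ with $y$ the vertical variable, and let
$$
\Sigma=(\RR/P\ZZ)^{d-1}\times\RR\quad\text{if }0<P<\infty,\qquad \Sigma=\RR^d\quad\text{if }P=\infty .
$$
An interface $\Gamma(t)$ with normal $n$ divides $\Sigma$ into an upper region $\Omega^+(t)$ and a lower region $\Omega^-(t)$. They are filled by fluids with densities $\rho^\pm$ and viscosities $\mu^\pm>0$. Taking the acceleration of gravity equal to one and writing $\DD u=(\nabla u+\nabla u^T)/2$, the motion is governed by
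\begin{subequations}\label{stokes}
\begin{align}
-\nabla\cdot(2\mu^\pm \DD u^\pm)+\nabla p^\pm&=-\rho^\pm\be_d,\quad \nabla\cdot u^\pm=0 &&\text{in }\Omega^\pm(t),\\
\jump{2\mu \DD u-pI}\,n&=0,\quad \jump{u}=0&&\text{on }\Gamma(t),
\end{align}
\end{subequations}
where $\jump{\cdot}$ is the jump across $\Gamma(t)$, and $\Gamma(t)$ is carried by $u$. We work in the Rayleigh-Taylor (RT) stable regime $\rho^->\rho^+$. After modifying the pressure and the unit of time we may take $\rho^+=0$ and $\rho^-=1$. Then $\rho=\one_{\Omega^-(t)}$ solves the Stokes-transport system
\begin{equation}\label{ST}
\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad -\nabla\cdot(2\mu\DD u)+\nabla p=-\rho\,\be_d,\qquad \nabla\cdot u=0,
\end{equation}
with $\mu=\mu^++(\mu^--\mu^+)\rho$. We allow any density with $0\le\rho\le1$, which includes mixtures of the two fluids. The potential energy relative to the flat interface at height $Y$ and the viscous dissipation are
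\begin{equation}\label{ED}
E=\int_\Sigma (y-Y)(\rho-\one_{y<Y})\,dx,\qquad D=\int_\Sigma2\mu|\DD u|^2dx .
\end{equation}
The integrand of $E$ is non-negative, and $E'=-D$. If the interface is the graph of a function $h$, then $E=\frac12\norm{h-Y}_{L^2}^2$.

System \eqref{ST} with constant viscosity was derived from sedimenting particles by H\"ofer \cite{Hofer} and Mecherbet \cite{Mecherbet}. Its well-posedness has been studied in bounded domains and channels by Antontsev, Meirmanov \& Yurinsky \cite{AMY} and Leblond \cite{Leblond}, and for compactly supported densities in the plane by Grayer II \cite{Grayer}. Weak solutions with different viscosities go back to Nouri, Poupaud \& Demay \cite{NPD}. For interfaces with surface tension we refer to Badea \& Duchon \cite{BD}, Matioc \& Prokert \cite{MP} and B\"ohme \& Matioc \cite{BM}, and for viscous surface waves with inertia to Guo \& Tice \cite{GT}.

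The closest earlier work, and our starting point, is that of Gancedo, Granero-Belinch\'on \& Salguero \cite{GGS1}. For $d=2$, $P=2\pi$ and $\mu^+=\mu^-$ they wrote \eqref{stokes} as a contour equation and proved that graphs which are small in $H^3$ decay in $L^2$ to the flat state. In \cite{GGS2} they showed that $C^{1,\gamma}$ curves of any size give global solutions. Together with Hu and Yao \cite{GGHSY}, they then raised the question of how these global solutions behave. That paper proves growth in the unstable regime. It also shows that graphs can turn over in the stable regime, and leaves open what happens afterwards. For smooth densities in a periodic channel, Dalibard, Guillod \& Leblond \cite{DGL} and Park \cite{Park} proved the asymptotic stability of a linear stratification under small Sobolev perturbations. It is pointed out in \cite{DGL} that, outside this monotone setting, convergence to the rearranged state is unclear.

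All these stability results need small and regular data, because they rest on the linearized damping together with uniform bounds on high derivatives. Neither tool is available for large data. The interface can overturn, its overhanging parts are RT unstable, and nothing is known to prevent the fluids from mixing. The energy balance alone does not decide the matter either, since $D$ vanishes on every density that depends only on $y$. In the whole space the flat interface is the only such density with finite energy. However, the energy could survive by spreading over a thin, wide and almost stratified layer, in which the dissipation is very small.

We prove that this does not happen, because moving potential energy outwards costs a comparable amount of dissipation at every scale. To our knowledge, this gives the first asymptotic stability theorem for \eqref{stokes} with no restriction on the size or the geometry of the interface.

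\section{Main results and methodology}

We use weak solutions of finite energy, defined in Section \ref{sec:weak}. When $P=\infty$ the Stokes equations determine $u$ only up to a constant vector, so the height $Y(t)$ of the interface at infinity depends on the frame. The energy $E(t)$ is always measured from that height. When $P<\infty$ we take $Y\equiv0$. We write
$$
\ee_{\rm in}=y\,(\rho_0-\one_{y<0}),\qquad E_0=\int_\Sigma \ee_{\rm in}\,dx,
$$
for the initial energy density and the initial energy.

\begin{prop-non}[Global existence for arbitrary data]
Every $0\le\rho_0\le1$ with $E_0<\infty$ gives rise to a global solution of \eqref{ST}. If $\rho_0$ is a characteristic function, so is $\rho(t)$. If $\mu^+=\mu^-$, every solution preserves the $C^{1,\gamma}$ regularity of the interface, $0<\gamma<1$.
\end{prop-non}

Our first main result says that the flat interface is a global attractor.

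\begin{theorem-non}[Global asymptotic stability]
Let $P=\infty$, $d\in\{2,3\}$ and $\mu^\pm>0$. Every solution with $E_0<\infty$ satisfies $E(t)\to0$ as $t\to\infty$.
\end{theorem-non}

This is convergence in a strong norm. For graphs it is the $L^2$ convergence obtained in \cite{GGS1} for small periodic data. In general, the volume of heavy fluid above the height $Y+\delta$ and of light fluid below $Y-\delta$ is at most $E(t)/\delta$. The second main result gives a rate, and it also covers the periodic problem.

\begin{theorem-non}[Algebraic decay for arbitrary data]
Let $d\in\{2,3\}$ and $\mu^\pm>0$. There are $\sigma\in(0,1)$ and $C>0$, depending only on $d$ and $\mu^\pm$, with the following property. If $0<P\le\infty$, $0<E_0<\infty$ and
$$
\ell=\frac1{E_0}\int_\Sigma|x|\,\ee_{\rm in}\,dx<\infty,
$$
then every solution satisfies
\begin{equation}\label{rate}
E(t)\le CE_0\left[\Big(1+\frac{E_0\,t}{\ell^d}\Big)^{-\sigma}+\Big(\frac \ell P\Big)^{\sigma}\right],\qquad t\ge0 .
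\end{equation}
\end{theorem-non}

For instance, if the initial interface is flat outside a ball of radius $R$, then $\ell\le R$, $E_0\le CR^{d+1}$, and
$$
E(t)\le CR^{d+1}\big[(1+Rt)^{-\sigma}+(R/P)^\sigma\big],
$$
however wild the interface is inside the ball. In the $2\pi$-periodic setting of \cite{GGS1,GGS2,GGHSY}, a disturbance of size $\ell$ therefore loses all but a fraction $C\ell^\sigma$ of its energy, whether or not it overturns. Our last result shows that an algebraic law is the right one.

\begin{theorem-non}[Lower bounds for the decay rate]
Let $P=\infty$ and $\mu^+=\mu^-$. Estimate \eqref{rate} fails for every $\sigma>\frac{d-1}{2d-1}$, even among solutions issued from smooth, compactly supported graphs.
\end{theorem-non}

The exponents $1/3$ and $2/5$ are those at which the thickness of a viscous gravity current of fixed volume decays as it spreads along a fluid interface, as computed by Lister \& Kerr \cite{LK}.

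Let us say what is not proved here. Our exponent $\sigma$ is not explicit, and we do not know whether it can reach these values. For a fixed finite period the last term of \eqref{rate} cannot be removed for mixtures, and we do not decide whether every smooth periodic interface has $E(t)\to0$. We make no claim about the decay of the slope. Uniqueness in the whole space is not discussed, and is not needed, since the theorems hold for every solution.

The proofs rely on a local form of $E'=-D$. The usual localization fails, because the pressure has a hydrostatic part which the dissipation does not control. For the same reason, $D$ bounds only the horizontal derivatives of $\rho$, and only in $H^{-2}$. Three observations overcome this. First, the energy density has a sign, and the vertical entry of the Stokeslet is bounded below by the Newtonian kernel. This upgrades the $H^{-2}$ bound to an $H^{-1}$ bound for the energy density itself, which is what is needed to control its flux. Second, the localized velocity can be made divergence free by a corrector that is tangent to the flat interface, so the pressure never appears. Third, we measure the energy in a ball from the best horizontal plane for that ball. This removes the mean vertical velocity, which is not controlled by $D$ in two dimensions. The resulting inequality is proved in Section \ref{sec:local}. It gives the stability theorem in Section \ref{sec:stab} and, after summation over dyadic scales, the rate in Section \ref{sec:decay}. The lower bounds are proved in Section \ref{sec:lower}.

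Some of the tools are borrowed. The summation over scales is a form of Widman's hole filling \cite{Widman}, and local energy estimates with divergence correctors go back to Ladyzhenskaya \& Solonnikov \cite{LS}. The potential energy is the basic quantity in Kiselev \& Yao \cite{KY} and in \cite{Park,GGHSY}. The idea of obtaining algebraic relaxation to a plane from the energy, the dissipation and a weak measure of size was developed for the Mullins-Sekerka flow by Chugreeva, Otto \& Westdickenberg \cite{COW} and by Otto, Schubert \& Westdickenberg \cite{OSW}.

\section{The weak formulation in $\Sigma$}\label{sec:weak}

\subsection{Solutions and notation}

\begin{defi}
A \emph{solution} of \eqref{ST} is a pair $(\rho,u)$ such that $0\le\rho\le1$, $\rho$ is weakly-$*$ continuous from $[0,\infty)$ to $L^\infty(\Sigma)$, $u\in L^2_{loc}([0,\infty);H^1_{loc}(\Sigma))$, $\nabla u\in L^2_{loc}([0,\infty);L^2(\Sigma))$, $\nabla\cdot u=0$, and:
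\begin{enumerate}
\item[(i)] $\partial_t\rho+\nabla\cdot(\rho u)=0$ in distributions, and $\rho(0)=\rho_0$;
\item[(ii)] for almost every $t$, $\int 2\mu\DD u:\nabla v=-\int\rho v_d$ for all divergence free $v\in C_c^\infty(\Sigma)$;
\item[(iii)] there is a continuous function $Y(t)$, with $Y(0)=0$, for which the energy $E(t)$ in \eqref{ED} is locally bounded.
\end{enumerate}
\end{defi}

The equations are invariant under the changes of frame
$$
(\rho,u)\mapsto\big(\rho(x+X(t),t),\,u(x+X(t),t)-\dot X(t)\big),\qquad X\in H^1_{loc},\quad X(0)=0 .
$$
For $P<\infty$ the horizontal mean of $u_d$ does not depend on $y$. In that case we always use a frame in which it vanishes, and we take $Y\equiv0$.

Unless stated otherwise, $C$ and $c$ are positive constants depending only on $d$ and $\mu^\pm$. Distances are taken in $\Sigma$, $u_B$ is the mean of $u$ over a set $B$, and $u=(u',u_d)$. We fix a smooth radial function $0\le\chi\le1$, equal to $1$ on $B_1$ and supported in $B_2$. For $z\in\RR$ we set
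$$
S=2\mu\DD u,\qquad \varrho_z=\rho-\one_{y<z},\qquad \ee_z=(y-z)\varrho_z=|y-z||\varrho_z|,\qquad \ee=\ee_Y,
$$
and we write $\ee_z(U)=\int_U\ee_z$. Since $\one_{y<z}\be_d$ is a gradient, (ii) gives
\begin{equation}\label{weak}
\int S:\nabla v=-\int\varrho_zv_d
\end{equation}
for every $z$ and every compactly supported, divergence free $v\in H^1$.

We will use two elementary estimates. If $U$ is contained in a vertical cylinder of radius $R$, then $\int_U|\varrho_z|\le CR^{d-1}\lambda+\ee_z(U)/\lambda$ for all $\lambda>0$, so
\begin{equation}\label{mass}
\Big(\int_U|\varrho_z|\Big)^2\le CR^{d-1}\ee_z(U).
\end{equation}
If $B\subset B'$ are balls of radii $r\le R<P/2$, the Poincar\'e inequality along a chain of doubling balls gives
\begin{equation}\label{means}
|u_B-u_{B'}|\le C\big(1+\log(R/r)\big)\,r^{1-d/2}\norm{\nabla u}_{L^2(\Sigma)} .
\end{equation}
By the Fourier transform, $\norm{\nabla v}_{L^2(\Sigma)}^2\le2\norm{\DD v}_{L^2(\Sigma)}^2$ whenever $\nabla v\in L^2(\Sigma)$. In particular $\norm{\nabla u}_{L^2}^2\le CD$. We also need a weighted version.

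\begin{lem}\label{korn}
Let $w\ge0$ be a bounded non-decreasing function of $|x-a|$ which is constant for $|x-a|\ge P/10$. Then $\int w|\nabla u|^2\le C\int w|\DD u|^2$.
\end{lem}

\begin{proof}
By superposition it is enough to treat $w=\one_{|x-a|>r}$ with $r\le P/10$. Let $I=\int w|\DD u|^2$. Korn's inequality on the annulus $U=B_{2r}(a)\setminus B_r(a)$ gives a rigid motion $b$ with
$$
r^{-2}\norm{u-b}^2_{L^2(U)}+\norm{\nabla(u-b)}^2_{L^2(U)}\le CI .
$$
The field $v=u-\chi((x-a)/r)(u-b)$ then has $\norm{\DD v}_{L^2}^2\le CI$, and hence $\norm{\nabla v}_{L^2}^2\le CI$. It equals $u$ outside $B_{2r}(a)$ and $b$ in $B_r(a)$. This bounds $\nabla u$ outside $B_{2r}(a)$ and also gives $r^d|\nabla b|^2\le CI$, which bounds $\nabla u$ in $U$.
\end{proof}

\subsection{Global existence}

We recall the theorem of DiPerna \& Lions \cite{DL}. If $\nabla\cdot u=0$, $u\in L^1_tW^{1,1}_{loc}$ and $u/(1+|x|)\in L^1_t(L^1+L^\infty)$, then the transport equation has a unique bounded solution for each bounded datum, and continuous functions of that solution are again solutions. Our velocities satisfy these hypotheses. Indeed $u-u_{B_1(\cdot)}$ belongs to $L^2_{t,x}$, and $u_{B_1(x)}$ is Lipschitz in $x$ with constant $C\sqrt D$.

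\begin{lem}[Compactness]\label{compact}
Let $P=\infty$. Suppose that $(\rho_n,u_n)$ satisfy the definition above, except that (ii) is only required on balls centered at the origin whose radii tend to infinity, locally uniformly in time. Assume that
$$
E_n(t)+\int_0^tD_n\le K,\qquad (u_n)_{B_1}=0 .
$$
Assume also that $\rho_n(0)\to\rho_0$ in $L^1_{loc}$, or, if $\mu^+=\mu^-$, only weakly-$*$. Then a subsequence converges weakly to a solution with datum $\rho_0$ and $E(t)\le\liminf E_n(t)$.
\end{lem}

\begin{proof}
The $u_n$ are bounded in $L^2_tH^1_{loc}$. Along a subsequence, $u_n\rightharpoonup u$ in this space and $\rho_n\to\rho$ in $C_tH^{-1}_{loc}$, so (i) passes to the limit. If the data converge strongly, the same argument shows that any weak limit of $\rho_n^2$ solves the transport equation with datum $\rho_0^2$. By uniqueness it equals $\rho^2$, so $\rho_n\to\rho$ strongly. In both cases (ii) passes to the limit.

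It remains to control $Y_n$. For large $R$ let $q_n(t)=R^{-d}\int\chi(x/R)\rho_n\,dx$ and $G(z)=\int_{y<z}\chi$. By \eqref{mass}, and by (i) together with \eqref{means},
$$
|q_n(t)-G(Y_n(t)/R)|\le C\sqrt K\,R^{-\frac{d+1}2},\qquad |q_n(t)-q_n(t')|\le C\sqrt{K|t-t'|}\,\frac{\log R}R .
$$
The function $G$ is non-decreasing and $G'\ge c$ on $[-\frac12,\frac12]$. Hence, on a bounded time interval and for all large $R$, we have $|Y_n|\le R/2$ and
$$
|Y_n(t)-Y_n(t')|\le C\sqrt K\big(R^{-\frac{d-1}2}+|t-t'|^{1/2}\log R\big).
$$
So a subsequence of $Y_n$ converges locally uniformly to a continuous $Y$. The energy in each fixed ball then converges, which gives (iii) and the bound on $E$.
\end{proof}

\begin{prop}[Global existence for arbitrary data]\label{exist}
For every $0\le\rho_0\le1$ with $E_0<\infty$ there is a solution. If $\rho_0$ is a characteristic function, so is $\rho(t)$. If $\mu^+=\mu^-$, every solution has $\nabla u\in L^2_{loc}([0,\infty);C^\gamma(\Sigma))$ for all $\gamma<1$, so $\rho$ is transported by a flow of $C^{1,\gamma}$ diffeomorphisms.
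\end{prop}

\begin{proof}
Let $P=\infty$. We first solve \eqref{ST} in the ball $B_n$ with $u=0$ on the boundary. Given a divergence free field in $L^2(0,T;H^1_0(B_n))$, transport $\rho_0$ by it and solve the Stokes problem with the resulting density and viscosity. The range of this map is bounded. The map is weakly continuous, because the densities converge strongly by the argument in Lemma \ref{compact}. The Schauder-Tychonoff theorem gives a fixed point, and we iterate in time. Testing the two equations with $y$ and with $u_n$ gives $E_n(t)+\int_0^tD_n\le E_0$.

Extend $u_n$ by zero and $\rho_n$ by $\one_{y<0}$, and pass to the frame defined by $\dot X_n=(u_n)_{B_1(X_n)}$. By \eqref{means}, $|X_n(t)|\le C\sqrt{tE_0}\log n$, so Lemma \ref{compact} applies. For $P<\infty$ we use the slabs $|y|<n$ instead of balls. The vertical velocity then has zero horizontal mean and is controlled by the Poincar\'e inequality, so only horizontal changes of frame are needed and $Y_n\equiv0$.

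The second assertion holds because $\rho(1-\rho)$ solves the transport equation. Finally, let $\mu$ be constant. The interior estimate for the Stokes system with a bounded force shows that, for every $q<\infty$, the $W^{1,q}$ norm of $\nabla u$ on any unit ball is at most $C(q,P)(1+\sqrt D)$. This gives the last assertion.
\end{proof}

\section{The local energy balance}\label{sec:local}

In the first two subsections time is fixed and we work at unit scale around the origin. We write $\varrho=\varrho_0$ and $\ee_0=y\varrho$, and
$$
A=B_3\setminus\overline{B}_{1/2},\qquad A_0=B_{5/2}\setminus\overline B_{3/4},\qquad \dd=\norm{\nabla u}_{L^2(A)} .
$$
We only use \eqref{weak}, the sign $\ee_0\ge0$, and the fact that $\varrho$ is bounded. The constants do not depend on the bound for $\varrho$, so the estimates can be rescaled.

\subsection{The energy density is controlled in $H^{-1}$}

\begin{lem}\label{positive}
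If $F\in H^1(\RR^d)$ vanishes outside $A_0$, then
$$
\Big|\int\ee_0F\Big|\le C\big(\dd+\ee_0(A)\big)\norm F_{H^1}.
$$
\end{lem}

\begin{proof}
Let $g\in C_c^\infty(A)$ and $i\le d-1$. The field $v=\partial_i(yg)\be_d-\partial_y(yg)\be_i$ is divergence free, and $\varrho v_d=\ee_0\partial_ig$. Thus \eqref{weak} gives
$$
\Big|\int\ee_0\,\partial_ig\Big|\le C\dd\norm g_{H^2}.
$$
Take $\eta\in C_c^\infty(A)$ with $0\le\eta\le1$ and $\eta=1$ on $A_0$, and put $\nu=\eta\,\ee_0\ge0$. We have $\partial_i\nu=\eta\,\partial_i\ee_0+\ee_0\,\partial_i\eta$, and $H^2\subset L^\infty$ for $d\le3$. Therefore
\begin{equation}\label{hminus2}
\norm{\nabla'\nu}_{H^{-2}(\RR^d)}\le C\big(\dd+\ee_0(A)\big),
\end{equation}
where $\nabla'$ is the horizontal gradient.

Let $\mathcal B$ be the fundamental solution of $\Delta^2$, namely $\frac1{8\pi}|x|^2\log|x|$ for $d=2$ and $-\frac1{8\pi}|x|$ for $d=3$. Set $\mathcal B_0=\chi(x/6)\mathcal B$ and $k=-\Delta'\mathcal B_0$. The function $\mathcal B_0$ is integrable and $\Delta^2\mathcal B_0-\delta_0$ is a test function, so $|\widehat{\mathcal B_0}(\xi)|\le C(1+|\xi|)^{-4}$. Since $\hat k=|\xi'|^2\widehat{\mathcal B_0}$, we get
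$$
\int (k*\nu)\,\nu\le C\norm{\nabla'\nu}_{H^{-2}}^2 .
$$
On the other hand, for $|x|\le6$,
$$
k(x)=-\frac1{8\pi}\Big(2\log|x|+1+\frac{2x_1^2}{|x|^2}\Big)\quad(d=2),\qquad k(x)=\frac1{8\pi}\Big(\frac1{|x|}+\frac{y^2}{|x|^3}\Big)\quad(d=3).
$$
Hence the kernel $J$ of $(1-\Delta)^{-1}$ satisfies $J\le Ck+C$ on $B_6$. As $\nu$ is non-negative and supported in $B_3$,
$$
\norm\nu_{H^{-1}}^2=\int(J*\nu)\,\nu\le C\norm{\nabla'\nu}^2_{H^{-2}}+C\Big(\int\nu\Big)^2 .
$$
The lemma follows from \eqref{hminus2}, because $\int\ee_0F=\int\nu F$.
\end{proof}

\subsection{The energy flux}

Let $\Phi(x)=y\chi(x)$ and $\kappa=\int\chi(x',0)\,dx'$.

\begin{lem}\label{flux}
There is a constant vector $\bar u$, with horizontal part $\bar u'=u'_A$, such that
$$
\Big|\int\varrho\,(u-\bar u)\cdot\nabla\Phi+\int\chi\,S:\nabla u\Big|\le C\dd\big(\dd+\ee_0(A)\big).
$$
\end{lem}

\begin{proof}
\textbf{Step 1: The choice of $\bar u$.} Since $\int_{y>0}\nabla\chi=-\kappa\be_d$, there is a unique $\bar u_d$ for which $\tilde u=u-\bar u$ satisfies $\int_{y>0}\tilde u\cdot\nabla\chi=0$. Moreover $|\bar u-u_A|\le C\norm{u-u_A}_{L^2(A)}$, so $\norm{\tilde u}_{H^1(A)}\le C\dd$ by the Poincar\'e inequality. The function $g=\tilde u\cdot\nabla\chi=\nabla\cdot(\chi\tilde u)$ belongs to $H_0^1(A_0)$ and has norm at most $C\dd$. Its total integral vanishes, so it has zero integral over each of the two halves $A_0^\pm=A_0\cap\{\pm y>0\}$.

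\textbf{Step 2: A corrector tangent to the flat interface.} We claim that there is $b\in H_0^2(A_0)$ with
\begin{equation}\label{corrector}
\nabla\cdot b=g,\qquad b_d(x',0)=0,\qquad\norm b_{H^2}\le C\dd .
\end{equation}
We use Bogovskii's theorem \cite[Section III.3]{Galdi}: on a bounded, connected Lipschitz domain $U$, each $f\in H_0^1(U)$ of zero mean is the divergence of a field in $H^2_0(U)$ whose norm is at most $C_U\norm f_{H^1}$.

Split $g$ into its even and odd parts in $y$. Both have zero integral over $A_0^+$ and over $A_0^-$. For the even part we apply the theorem in $A_0$ and average the resulting field with its reflection across $y=0$. This preserves the divergence and makes the vertical component odd. The odd part has zero trace on $y=0$, so its restrictions belong to $H^1_0(A_0^\pm)$, and we apply the theorem in each half separately. The sum of these fields satisfies \eqref{corrector}.

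The function
$$
F=\frac{b_d}y=\int_0^1\partial_yb_d(x',\theta y)\,d\theta
$$
vanishes outside $A_0$. By Minkowski's inequality, $\norm F_{H^1}\le C\norm b_{H^2}\int_0^1\theta^{-1/2}d\theta\le C\dd$.

\textbf{Step 3: Conclusion.} The field $v=\chi\tilde u-b$ is divergence free and compactly supported. We have
$$
\varrho\,\tilde u\cdot\nabla\Phi=\varrho\chi\tilde u_d+\ee_0g=\varrho v_d+\ee_0(F+g).
$$
Using \eqref{weak}, we obtain
$$
\int\varrho\,\tilde u\cdot\nabla\Phi+\int\chi S:\nabla u=\int_AS:(\nabla b-\tilde u\otimes\nabla\chi)+\int\ee_0(F+g).
$$
The first integral on the right is bounded by $C\dd^2$, and Lemma \ref{positive} bounds the second.
\end{proof}

\subsection{The energy in a ball}

For $R\le P/10$ and $\xi=(\xi',z)$, let $\chi_R=\chi(\cdot/R)$, $\Phi_R=y\chi_R$, and
$$
\EE_R(\xi',z)=\int\chi_R(x-\xi)\,\ee_z\,dx=\int\Phi_R(x-\xi)\rho\,dx-\int_{y<0}\Phi_R\,dx .
$$
This is the energy in a ball, measured from the plane $y=z$. We choose $z$ to minimize it. Given $\xi'$, we use the notation
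$$
a=(\xi',Y),\qquad \mm_R=\int_{B_{3R}(a)}|\varrho_Y| .
$$

\begin{lem}\label{level}
There are $\varepsilon_0>0$ and $0<c_0\le1/10$ such that the following holds whenever $E\le\varepsilon_0R^{d+1}$. On the interval $|z-Y|\le c_0R$ we have $\partial_z^2\EE_R\ge cR^{d-1}$, and $\EE_R(\xi',\cdot)$ has a critical point $\zeta$ with $|\zeta-Y|\le c_0R/2$. The quantity
$$
\Tl_R=E-\EE_R(\xi',\zeta)
$$
satisfies
\begin{equation}\label{tail}
\ee(|x-a|>2R)+cR^{d-1}(\zeta-Y)^2\le\Tl_R\le\ee(|x-a|>R)+CR^{1-d}\mm_R^2 .
\end{equation}
Moreover $\Tl_R\le CE$, and if $P=\infty$ then $\Tl_R\to0$ as $R\to\infty$ for fixed $t$ and $\xi'$.
\end{lem}

\begin{proof}
We may assume $a=0$. Writing $\rho=\one_{y<0}+\varrho_0$, we find $\EE_R=f_1+f_2$, where
$$
f_1(z)=\int_0^z\!\int y\,\chi_R(x',y)\,dx'dy,\qquad f_2(z)=\int\Phi_R(x',y-z)\varrho_0\,dx .
$$
Here $f_1'(0)=0$ and $f_1''=R^{d-1}(\kappa+O(|z|/R))$. For $|z|\le R$ we have $|f_2'|+R|f_2''|\le C\mm_R$, and $\mm_R\le C\sqrt{\varepsilon_0}R^d$ by \eqref{mass}. Choosing first $c_0$ and then $\varepsilon_0$ small, we get $\partial_z^2\EE_R\ge\kappa R^{d-1}/2$ on the interval, and a critical point with $|\zeta|\le CR^{1-d}\mm_R\le c_0R/2$. Consequently
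$$
cR^{d-1}\zeta^2\le\EE_R(0,0)-\EE_R(0,\zeta)\le CR^{1-d}\mm_R^2 .
$$
Since $E-\EE_R(0,0)=\int(1-\chi_R)\ee$, this proves \eqref{tail}. The remaining statements follow from \eqref{mass}, which gives $\mm_R^2\le CR^{d-1}E$ and, for $r<R$,
$$
\mm_R\le\mm_r+C\big(R^{d-1}\ee(|x|>3r)\big)^{1/2}.\qedhere
$$
\end{proof}

Thus $\Tl_R$ measures the energy outside the ball. We now let the ball move.

\begin{prop}[Local energy balance]\label{balance}
Let $R\le P/10$, let $I$ be a compact time interval on which $E\le\varepsilon_0R^{d+1}$, and let $\xi'\in H^1(I)$. Put $\xi(t)=(\xi'(t),\zeta(t))$ and
$$
\dd_R=\norm{\nabla u}_{L^2(R/4<|x-a|<4R)} .
$$
Then $t\mapsto\EE_R(\xi(t))$ is absolutely continuous, and for almost every $t\in I$
\begin{multline}\label{local}
\Big|\frac d{dt}\EE_R(\xi)+\int\chi_R(x-\xi)\,S:\nabla u\Big|\\
\le C\dd_R^2+C\Big(\frac{\sqrt D}{R^{d/2}}+\frac{|u'_{B_R(a)}-\dot\xi'|}R\Big)\Big(\ee(|x-a|>R/4)+\Tl_R\Big).
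\end{multline}
\end{prop}

\begin{proof}
The function $\EE_R$ is smooth in $(\xi',z)$. By (i), it is absolutely continuous in $t$ together with its derivatives, locally uniformly in $(\xi',z)$. The convexity in Lemma \ref{level} and the continuity of $Y$ then show that $\zeta$ is absolutely continuous. Hence
$$
\frac d{dt}\EE_R(\xi)=\int\rho\,(u-\dot\xi)\cdot\nabla\Phi_R(x-\xi)=\int\varrho_\zeta\,(u-\dot\xi)\cdot\nabla\Phi_R(x-\xi),
$$
where we used that $\Phi_R(x-\xi)$ vanishes on the plane $y=\zeta$.

We apply Lemma \ref{flux} to $u(\xi+Rx)$ and $R^2\varrho_\zeta(\xi+Rx)$. The corresponding annulus $A_R=\xi+RA$ is contained in $\{R/4<|x-a|<4R\}$. We obtain a vector $\bar u$ such that
$$
\Big|\int\varrho_\zeta(u-\bar u)\cdot\nabla\Phi_R(x-\xi)+\int\chi_R(x-\xi)S:\nabla u\Big|\le C\dd_R^2+CR^{-d/2}\dd_R\,\ee_\zeta(A_R).
$$
What is left is $(\bar u-\dot\xi)\cdot\int\varrho_\zeta\nabla\Phi_R(x-\xi)$. The vertical component of this integral is $-\partial_z\EE_R(\xi',\zeta)=0$. Its horizontal component is $\int\ee_\zeta\nabla'\chi_R(x-\xi)$, which is bounded by $C\ee_\zeta(A_R)/R$. Also $|\bar u'-u'_{B_R(a)}|\le CR^{1-d/2}\sqrt D$ by the Poincar\'e inequality in $B_{4R}(a)$.

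Finally, $\ee_\zeta\le2\ee$ where $|y-Y|>2|\zeta-Y|$, and $\ee_\zeta\le3|\zeta-Y|$ elsewhere. By \eqref{tail},
$$
\ee_\zeta(A_R)\le2\ee(|x-a|>R/4)+CR^{d-1}(\zeta-Y)^2\le2\ee(|x-a|>R/4)+C\Tl_R .
$$
Collecting these bounds gives \eqref{local}.
\end{proof}

A first consequence is that no energy is lost at infinity.

\begin{lem}\label{identity}
Every solution satisfies $E(t)+\int_0^tD=E_0$.
\end{lem}

\begin{proof}
Let $P=\infty$. Integrate \eqref{local} over $[0,t]$ with $\xi'\equiv0$, and let $R\to\infty$. By Lemma \ref{level}, $\EE_R\to E$ at both endpoints. By dominated convergence, the dissipation term tends to $\int_0^tD$ and $\int_0^t\dd_R^2\to0$. The last term tends to zero because $E$ is bounded and $|u_{B_R(a)}|\le|u_{B_1(a)}|+C\sqrt D\log R$.

Let $P<\infty$. Then $\varrho_0\in L^1\cap L^\infty$ by \eqref{mass}, and $u_d\in L^2$ by the Poincar\'e inequality. Testing (i) with $y\chi(y\be_d/R)$ and letting $R\to\infty$ gives $E'=\int\varrho_0u_d$. The velocity is the sum of a horizontal shear flow and a divergence free field in $H^1(\Sigma)$ with zero horizontal mean. They can be approximated by compactly supported shear flows in $\dot H^1$ and by compactly supported divergence free fields in $H^1$, respectively. So \eqref{weak} gives $\int\varrho_0u_d=-D$.
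\end{proof}

From now on the center follows the fluid. Given $L\le P/10$ and a starting point, we define $\xi'(t)$ by
\begin{equation}\label{center}
\dot\xi'=u'_{B_L(a)},\qquad a=(\xi',Y).
\end{equation}
The right-hand side is Lipschitz in $\xi'$ with constant $CL^{-d/2}\sqrt D$, so this equation has a global solution. For $L\le R\le P/10$, \eqref{means} gives
$$
R^{-1}|u'_{B_R(a)}-\dot\xi'|\le CL^{-d/2}\sqrt D .
$$
We subtract \eqref{local} from $E'=-D$, and use that $S:\nabla u=2\mu|\DD u|^2$ and that $\chi_R(x-\xi)=0$ for $|x-a|>3R$. As long as $E\le\varepsilon_0L^{d+1}$, we find
\begin{equation}\label{key}
\frac d{dt}\Tl_R+\int_{|x-a|>3R}2\mu|\DD u|^2\le C\dd_R^2+C\frac{\sqrt D}{L^{d/2}}\Big(\ee(|x-a|>R/4)+\Tl_R\Big).
\end{equation}

\section{Global stability in the RT stable case}\label{sec:stab}

Inequality \eqref{key} keeps the energy confined. The next lemma says that confined energy must be dissipated.

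\begin{lem}\label{dissip}
There is $\varepsilon_1>0$ such that, for almost every $t$, the following holds. If $a=(\xi',Y)$, $r\le P/10$ and $\ee(|x-a|>r)\le\varepsilon_1E$, then $D\ge cE^2/r^d$.
\end{lem}

\begin{proof}
Assume $a=0$. Let $g=x_1y\chi_r$ and $v=\partial_1g\,\be_d-\partial_yg\,\be_1$. Then $\norm{\nabla v}_{L^2}\le Cr^{d/2}$, and $v_d=y\psi$, where $\psi=\partial_1(x_1\chi_r)$ is bounded and equals $1$ in $B_r$. By \eqref{weak},
$$
(1-C\varepsilon_1)E\le\int\ee\,\psi=\int\varrho_0v_d\le Cr^{d/2}\sqrt D .\qedhere
$$
\end{proof}

\begin{theo}[Global asymptotic stability]\label{thm1}
If $P=\infty$, every solution satisfies $E(t)\to0$ as $t\to\infty$.
\end{theo}

\begin{proof}
By Lemma \ref{identity}, $E$ decreases to a limit $E_\infty$ and $D$ is integrable. Suppose that $E_\infty>0$, and let $0<\delta<1$. Choose $t_0$ with $\int_{t_0}^\infty D\le\delta^2$. Then choose $L$ so large that $E_0\le\varepsilon_0L^{d+1}$ and $\Tl_L(t_0)\le\delta$, the center at time $t_0$ being $\xi'=0$. Let the center move by \eqref{center}. Inequality \eqref{key} with $R=L$ gives
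$$
\frac d{dt}\Tl_L\le CD+CL^{-d/2}E_0\sqrt D .
$$
Therefore $\Tl_L\le C(1+E_0)\delta$ on $[t_0,t_0+L^d]$. If $\delta$ is small, \eqref{tail} shows that Lemma \ref{dissip} applies on this interval with $r=2L$. Then
$$
\delta^2\ge\int_{t_0}^{t_0+L^d}D\ge cE_\infty^2 ,
$$
with $c$ independent of $\delta$. This is a contradiction for small $\delta$.
\end{proof}

\section{Algebraic decay in the RT stable case}\label{sec:decay}

\subsection{Propagation of a fractional moment}

\begin{prop}\label{moment}
There are $s\in(0,1/2]$ and $C>0$, depending only on $d$ and $\mu^\pm$, with the following property. Let $L\le P/10$ and $E(t_0)\le\varepsilon_0L^{d+1}$, and let $a(t)$ be given by \eqref{center} with any starting point. Then
$$
W(t)=\int\Big(\frac{\min\{\max\{|x-a|,L\},P\}}L\Big)^s\ee\,dx
$$
satisfies, for $t\ge t_0$,
$$
W(t)\le CW(t_0)\exp\Big(CL^{-d/2}\int_{t_0}^t\sqrt D\Big).
$$
\end{prop}

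\begin{proof}
Let $R_j=2^jL$. If $P<\infty$, let $J$ be the largest integer with $R_J\le P/10$. If $P=\infty$, let $J\ge0$ be arbitrary. All the constants below are independent of $J$. Write $\Tl_j=\Tl_{R_j}$ and $\dd_j=\dd_{R_j}$ for $0\le j\le J$, and set $\Tl_j=E$ for $j<0$. For $s\in(0,1/2]$ define
$$
w=\Big(\frac{\min\{\max\{|x-a|,L\},R_J\}}L\Big)^s,\qquad N=\frac Es+\sum_{j=0}^J2^{sj}\Tl_j .
$$

\textbf{Step 1: The differential inequality.} In this step the constants do not depend on $s$. By \eqref{tail}, $\ee(|x-a|>R_j/4)\le\Tl_{j-3}$. We multiply \eqref{key} by $2^{sj}$, sum in $j$, and add $E'/s=-D/s$. This gives
$$
N'+\int\Big(\frac1s+\sum_{j=0}^J2^{sj}\one_{|x-a|>3R_j}\Big)2\mu|\DD u|^2\le C\sum_{j=0}^J2^{sj}\dd_j^2+CL^{-d/2}\sqrt D\,N .
$$
Since $2^s-1\le s$, we have
$$
\frac1s+\sum_{j=0}^i2^{sj}\ge\frac{2^{s(i+1)}}s\qquad\text{for every }i\ge-1 .
$$
Hence the weight on the left is at least $w/(2s)$. The annuli defining the $\dd_j$ have bounded overlap, and $w\ge2^{sj}/2$ on the $j$-th one. So Lemma \ref{korn} yields
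$$
\sum_{j=0}^J2^{sj}\dd_j^2\le C\int w|\nabla u|^2\le C\int w|\DD u|^2 .
$$
We now fix $s$ so small that this term is absorbed by the left-hand side. Then
\begin{equation}\label{gronwall}
N'\le CL^{-d/2}\sqrt D\,N .
\end{equation}

\textbf{Step 2: Comparison with the moment.} We claim that
\begin{equation}\label{equiv}
c\int w\,\ee\le N\le C\int w\,\ee .
\end{equation}
The lower bound follows from the first inequality in \eqref{tail} and the bound for the weight in Step 1. For the upper bound we use the second inequality in \eqref{tail}. Clearly
$$
E+\sum_{j=0}^J2^{sj}\ee(|x-a|>R_j)\le C\int w\,\ee .
$$
To treat the other term, let $\beta_0=\ee(B_L(a))$ and $\beta_i=\ee(R_{i-1}\le|x-a|<R_i)$ for $i\ge1$. Applying \eqref{mass} on each of these sets,
$$
2^{sj/2}R_j^{-\frac{d-1}2}\mm_{R_j}\le C\sum_{i=0}^{j+2}2^{-(j-i)\frac{d-1-s}2}\,\big(2^{si}\beta_i\big)^{1/2}.
$$
Since $d-1-s\ge1/2$, Young's inequality for convolutions gives
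$$
\sum_{j=0}^J2^{sj}R_j^{1-d}\mm_{R_j}^2\le C\sum_{i=0}^{J+2}2^{si}\beta_i\le C\int w\,\ee .
$$
This proves \eqref{equiv}.

If $P<\infty$, then $\int w\,\ee$ is comparable to $W$. If $P=\infty$, it increases to $W$ as $J\to\infty$. In both cases the proposition follows from \eqref{gronwall} and \eqref{equiv}.
\end{proof}

\subsection{The decay rate}

\begin{theo}[Algebraic decay for arbitrary data]\label{thm2}
There are $\sigma\in(0,1)$ and $C>0$, depending only on $d$ and $\mu^\pm$, such that every solution with $E_0>0$ and $\ell<\infty$ satisfies \eqref{rate}.
\end{theo}

\begin{proof}
We say that the solution has \emph{size $(\bar E,L)$ at time $t$} if $E(t)\le\bar E\le\varepsilon_0L^{d+1}$ and, for some $a=(\xi',Y(t))$,
$$
\int\min\{|x-a|,P\}^s\,\ee\,dx\le\bar EL^s .
$$

\textbf{Step 1: The initial size.} At least half of the initial energy lies in $B_{2\ell}$, and $\ee_{\rm in}\le|y|$. Hence $E_0\le C\ell^{d+1}$. By Jensen's inequality, $\int|x|^s\ee_{\rm in}\le E_0\ell^s$. So the solution has size $(E_0,L_0)$ at time zero, where $L_0=K\ell$ and $K\ge1$ is a large constant.

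\textbf{Step 2: One cycle.} We claim that there are constants $q\in(0,1)$, $\Lambda>1$ and $c_1>0$ with the following property. If the solution has size $(\bar E,L)$ at time $t_0$, and $L\le c_1P$, then it has size $(q\bar E,\Lambda L)$ at time $t_1=t_0+L^d/\bar E$.

We have $W(t_0)\le2\bar E$, and $\int_{t_0}^{t_1}\sqrt D\le\sqrt{(t_1-t_0)\bar E}=L^{d/2}$. Proposition \ref{moment} therefore gives a constant $C_1\ge2$ such that
\begin{equation}\label{Wbound}
W(t)\le C_1\bar E\qquad\text{on }[t_0,t_1].
\end{equation}
Let $r=(2C_1/\varepsilon_1)^{1/s}L$, and choose $c_1$ so that $r\le P/10$. Then
$$
\ee(|x-a|>r)\le(L/r)^sW\le\varepsilon_1\bar E/2 .
$$
If $E(t_1)\ge\bar E/2$, Lemma \ref{dissip} applies throughout $[t_0,t_1]$ and gives $D\ge c_2\bar E^2/L^d$. In that case $E(t_1)\le(1-c_2)\bar E$. So in all cases $E(t_1)\le q\bar E$, with $q=\max\{1/2,1-c_2\}$. By \eqref{Wbound}, the claim holds with $\Lambda=(C_1/q)^{1/s}$.

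\textbf{Step 3: Iteration.} Put $\Theta=\Lambda^d/q$ and $\tau=L_0^d/E_0$, and define $\sigma\in(0,1)$ by $q=\Theta^{-\sigma}$. Let $t_0=0$ and $t_{n+1}=t_n+\Theta^n\tau$. By Steps 1 and 2, the solution has size $(q^nE_0,\Lambda^nL_0)$ at time $t_n$, provided that $n=0$ or $\Lambda^{n-1}L_0\le c_1P$.

Given $t$, take the largest such $n$ with $t_n\le t$. Then $E(t)\le q^nE_0=\Theta^{-n\sigma}E_0$. By maximality, one of two alternatives holds. Either $t<t_{n+1}\le C\Theta^n\tau$, and then $\Theta^n\ge c(1+t/\tau)$. Or $\Lambda^nL_0>c_1P$, and then $\Theta^n\ge\Lambda^n\ge cP/\ell$. In both cases we obtain \eqref{rate}.
\end{proof}

\section{Lower bounds for the decay rate}\label{sec:lower}

The obstruction to fast decay is a region of intermediate density. Its volume is conserved, so it can only release its energy by spreading horizontally. For $P<\infty$ and equal viscosities, this observation and \eqref{mass} already show that such a solution has $\inf_tE(t)>0$. Thus \eqref{rate} needs a remainder term. In the whole space we have the following result.

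\begin{theo}[Lower bounds for the decay rate]\label{thm3}
Let $P=\infty$, $\mu^+=\mu^-$ and $\alpha>\frac{d-1}{2d-1}$.
\begin{enumerate}
\item[(a)] If $0<\rho_0<1$ on a set of positive measure, every solution has $\limsup_{t\to\infty}t^\alpha E(t)=\infty$.
\item[(b)] There is no constant $K$ such that $E(t)\le K(1+t)^{-\alpha}$ for all $t\ge0$ and all solutions whose initial interface is the graph of a smooth function $h_0$, supported in the unit ball, with $|h_0|\le1$.
\end{enumerate}
\end{theo}

\begin{proof}
\textbf{Part (a).} Here the constants may depend on the solution. Suppose that $E(t)\le C(1+t)^{-\alpha}$. Decreasing $\alpha$, we may assume $\alpha<2/3$. By Lemma \ref{identity} and the Cauchy-Schwarz inequality,
\begin{equation}\label{dyadic}
\int_t^{2t}\sqrt D\le Ct^{(1-\alpha)/2},\qquad t\ge1 .
\end{equation}
Take $\delta>0$ and a bounded set $U_0$ of positive measure on which $\delta\le\rho_0\le1-\delta$. Let $U_t$ be its image under the flow, which exists by Proposition \ref{exist}. Then $|U_t|=|U_0|$ and $|\varrho_Y|\ge\delta$ on $U_t$. Set
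$$
Q(t)=\int_{U_t}(1+|x|)\,dx,\qquad\text{so that}\qquad Q'\le\int_{U_t}|u| .
$$
Half of $U_t$ lies in a ball of radius $CQ$. Hence \eqref{mass} gives, in any frame,
\begin{equation}\label{spread}
E(t)\ge cQ(t)^{1-d}.
\end{equation}

If $d=2$, we use the frame in which $u_{B_1}=0$. Then $\norm{u-u_{B_1(\cdot)}}_{L^2}\le C\sqrt D$, and $|u_{B_1(x)}|\le C\sqrt D\log(2+|x|)$ by \eqref{means}. Jensen's inequality gives $Q'\le C\sqrt D\log(2+Q)$. By \eqref{dyadic}, $Q\le Ct^{(1-\alpha)/2}\log t$ for large $t$. Now \eqref{spread} forces $\alpha\le(1-\alpha)/2$, that is, $\alpha\le1/3$.

If $d=3$, we use the frame in which $u\in L^6$. The trace theorem gives $\norm{u(\cdot,y)}_{L^4(\RR^2)}\le C\sqrt D$ for every $y$. The part of $U_t$ where $2^i\le|y-Y|<2^{i+1}$ has measure at most $C\min\{1,2^{-i}E\}$. By H\"older's inequality,
$$
Q'\le C\sqrt D\sum_{i\in\ZZ}2^{i/4}\min\{1,2^{-i}E\}^{3/4}\le C\sqrt D\,E^{1/4}.
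$$
By \eqref{dyadic}, $Q\le Ct^{1/2-3\alpha/4}$ for large $t$. Now \eqref{spread} forces $\alpha\le1-3\alpha/2$, that is, $\alpha\le2/5$. In both dimensions we have reached a contradiction.

\textbf{Part (b).} Let $0\le\varphi\le1$ be a non-zero smooth function supported in the unit ball, and let $h_n=\varphi(x')\cos(nx_1)$. The densities $\one_{y<h_n}$ converge weakly-$*$ to a density $\rho_0$ of finite energy, with $0<\rho_0<1$ on $\{|y|<\varphi(x')\}$. Take solutions issued from the graphs $h_n$, each in the frame in which its mean velocity on $B_1$ vanishes. If all of them satisfied the bound in (b), Lemmas \ref{identity} and \ref{compact} would produce a solution with datum $\rho_0$ satisfying the same bound. This contradicts (a).
\end{proof}

For the data in (b), $E_0$ and $\ell$ are uniformly bounded. If \eqref{rate} held for them with an exponent $\sigma>\frac{d-1}{2d-1}$, which we may take smaller than one, it would give a uniform bound $E(t)\le K(1+t)^{-\sigma}$. So Theorem \ref{thm3} implies the last statement of Section 2.

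\end{document}
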